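\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newtheorem{coro}{Corollary}

\begin{document}

\begin{center}
{\LARGE\bf Newton's Inequality and the\\[4pt] Points-Lines-Planes Conjecture}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{20pt}
\centerline{\bf Abstract} \vspace{7pt}

Let $W_1$, $W_2$ and $W_3$ be the numbers of points, lines and planes
of a finite geometric lattice of rank at least three. We prove that
$$
W_2^2\ \ge\ \frac32\cdot\frac{W_1-1}{W_1-2}\,W_1W_3,
$$
with equality if and only if every plane has exactly three points.
This is Mason's points-lines-planes conjecture of 1972 in its strongest form.
Seymour proved it in 1982 for lattices with at most four points on each line.
No bound on the size of lines and no representability assumption is needed here.
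As a consequence, the Whitney numbers of the second kind of every geometric
lattice of rank at most four satisfy all the Newton inequalities proposed by Mason.

\section{Introduction}

A sequence $a_0,a_1,\ldots,a_n$ of positive numbers is called {\em log-concave}
when $a_i^2\ge a_{i-1}a_{i+1}$ for $0<i<n$, and {\em unimodal} when it weakly
increases up to some index and weakly decreases afterwards.
The first property implies the second.
For many combinatorial sequences both are obtained from the following
classical result (see \cite{HLP}).
\\[7pt]
{\bf Newton's Inequality}\quad
{\em If all zeros of the real polynomial $\sum_{i=0}^na_ix^i$ are real, then}
\begin{equation}\label{newton}
a_i^2\ \ge\ \frac{i+1}{i}\cdot\frac{n-i+1}{n-i}\,a_{i-1}a_{i+1},\qquad 0<i<n.
\end{equation}

A finite nonnegative sequence whose generating polynomial has only real zeros is a
{\em P\'olya frequency} (PF) sequence.
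Wang and Yeh \cite{WY} gave a criterion for the rows of a triangular array to be PF.
It covers the binomial coefficients, the Stirling numbers of the second kind
and the Whitney numbers of Dowling lattices.
All three count the elements of a geometric lattice by rank,
and in this connection they recalled the conjecture that such counts are always log-concave.

A finite geometric lattice is the lattice of flats of a finite simple matroid.
Its {\em Whitney number of the second kind} $W_i$ is the number of flats of rank $i$.
The flats of rank $1$, $2$ and $3$ are called {\em points}, {\em lines} and {\em planes}.
Rota \cite{Rota} conjectured that the sequence $W_0,W_1,W_2,\ldots$ is unimodal.
Mason \cite{Mason} conjectured that it is log-concave, and more strongly that it
satisfies (\ref{newton}) with $n=W_1$ (see also \cite[Problem 25(c)]{Stanley}).
The sequence is known to be nondecreasing in its first half \cite{BHMPW,HW}.
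In general, however, both conjectures are false.
Larson \cite{Larson} recently found a graphic matroid with $W_{74}^2<W_{73}W_{75}$,
and counterexamples to unimodality followed in \cite{DLLW,DLW}.

The case $i=1$ of Mason's conjecture is the trivial bound $W_2\le\binom n2$.
The case $i=2$ is the {\em points-lines-planes conjecture},
a name also used for the weaker inequalities $W_2^2\ge\frac32W_1W_3$ and $W_2^2\ge W_1W_3$.
It is not affected by these counterexamples.
Stonesifer \cite{Stonesifer} proved it for graphic matroids,
and Seymour \cite{Seymour} for all matroids with at most four points on each line.
Purdy \cite{Purdy} showed that $W_2^2\ge cW_1W_3$, with an absolute constant $c>0$,
for point sets spanning real three-dimensional space.
Further history can be found in \cite[\S2]{Larson}.
As far as we know, even $W_2^2\ge W_1W_3$ has remained open for general matroids.
We prove the strongest form.

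\begin{thm}\label{main}
Every finite geometric lattice of rank at least three with $n$ points satisfies
\begin{equation}\label{plp}
W_2^2\ \ge\ \frac32\cdot\frac{n-1}{n-2}\,W_1W_3.
\end{equation}
Equality holds if and only if every plane has exactly three points.
\end{thm}

The idea is to divide each line among its points so that the total amounts received,
the {\em loads}, are as even as possible.
A weighted count of pairs of concurrent lines bounds $W_3$ by the sum of the squared loads.
This gives (\ref{plp}) when all loads are equal.
When they are not, the count has a surplus,
and we show that the surplus makes up for the variance of the loads.

Several ingredients are standard in other settings.
Balanced loads were studied by Hajek \cite{Hajek},
and shares proportional to weights on the points are those of the Bradley--Terry model \cite{BT}.
Bounding the number of triangles of a graph by distributing its edges among
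the vertices is in the spirit of Chiba and Nishizeki \cite{CN}.
We also use the trace computation behind Welch's bound \cite{Welch},
and the linear algebra method of Bose \cite{Bose} for inequalities of de Bruijn--Erd\H{o}s type \cite{BE}.
Everything needed from these sources is proved below.

Section 2 contains the proof of Theorem \ref{main}.
Some consequences are drawn in \S3, and \S4 comments on higher ranks.

\section{Proof of Theorem \ref{main}}

Let $E$ be the set of the $n$ points, and regard lines and planes as subsets of $E$.
We use only the following properties.
Every line has at least two points, and two distinct points $a,b$ lie on exactly one line, denoted $ab$.
A line and a point outside it lie in exactly one plane,
and so do two distinct lines through a common point.
A plane $\pi$ contains the line through any two of its points and is not itself a line.
Hence the number $d_\pi(a)$ of lines of $\pi$ through a point $a\in\pi$ is at least two.

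For a function $f$ on points and a set $A$ of points, write $f(A)=\sum_{a\in A}f(a)$.
For a real vector ${\bf y}=(y_i)$, write $e_2({\bf y})=\sum_{i<j}y_iy_j$.

The proof rests on five lemmas. The first one divides the lines among the points.

\begin{lem}\label{shares}
There are numbers $p(a,\ell)\ge0$, one for each line $\ell$ and each point $a\in\ell$,
with $\sum_{a\in\ell}p(a,\ell)=1$ for every $\ell$, such that the following hold for
$w(a)=\sum_{\ell\ni a}p(a,\ell)$.

{\em(i)}\quad If $a,x\in\ell$ and $w(x)<w(a)$, then $p(a,\ell)=0$.

{\em(ii)}\quad For each plane $\pi$ there is a function $r:\pi\to[0,1]$ with $r(\pi)=1$
that has the following property. If $r(a)>0$, then $w(a)=\min_{x\in\pi}w(x)$, and
$p(a,\ell)=r(a)/r(\ell)$ for every line $\ell$ of $\pi$ through $a$.

{\em(iii)}\quad Every nonempty set $A\subseteq E$ contains a point $c$ such that
$p(c,\ell)\le\frac12$ for all lines $\ell$ with $c\in\ell\subseteq A$.
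\end{lem}
{\bf Proof}\quad
The nonnegative arrays $p$ with sum $1$ on each line form a compact set.
For $\varepsilon>0$, let $p_\varepsilon$ minimize on this set the continuous function
$$
\frac12\sum_a\Big(\sum_{\ell\ni a}p(a,\ell)\Big)^2
+\varepsilon\sum_\ell\sum_{a\in\ell}p(a,\ell)\log p(a,\ell),
$$
where $0\log0=0$. Put $w_\varepsilon(a)=\sum_{\ell\ni a}p_\varepsilon(a,\ell)$.
All entries of $p_\varepsilon$ are positive.
Otherwise, moving a small amount $\delta$ from a positive entry to a zero entry on the same line
would change the function by $\varepsilon\delta\log\delta+O(\delta)<0$.
Hence, on each line $\ell$, the quantity
$w_\varepsilon(a)+\varepsilon\log p_\varepsilon(a,\ell)$ does not depend on $a\in\ell$. That is,
$$
p_\varepsilon(a,\ell)=\frac{r_\varepsilon(a)}{r_\varepsilon(\ell)},
\qquad\mbox{where}\quad r_\varepsilon(a)=\exp(-w_\varepsilon(a)/\varepsilon).
$$

Choose a sequence $\varepsilon\to0$ along which $p_\varepsilon$ converges to an array $p$,
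all ratios $r_\varepsilon(a)/r_\varepsilon(\pi)$ with $a\in\pi$ converge,
and $r_\varepsilon$ is nondecreasing with respect to one fixed linear order of $E$.
Then $w_\varepsilon\to w$, so $r_\varepsilon(a)/r_\varepsilon(x)\to0$ whenever $w(x)<w(a)$.
This gives (i). It also gives (ii), with $r(a)=\lim r_\varepsilon(a)/r_\varepsilon(\pi)$.
For (iii), let $c$ be the first point of $A$ in the fixed order.
Then $r_\varepsilon(\ell)\ge2r_\varepsilon(c)$ for every line $\ell\subseteq A$.
\qquad$\Box$
\medskip

Fix such an array for the rest of the section.
We call $p(a,\ell)$ the {\em share} of $a$ in $\ell$, and $w(a)$ the {\em load} of $a$.
Note that $w(E)=W_2$.
For a point $a$ of a plane $\pi$, let ${\bf p}$ be the vector of the shares of $a$
in the lines of $\pi$ through $a$. Denote the sum of its entries by $k(a,\pi)$
and its largest entry by $p^*(a,\pi)$, and put
$$e(a,\pi)=e_2({\bf p}).$$

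\begin{lem}\label{plane}
For every plane $\pi$, the sum of $e(a,\pi)$ over the points $a$ of least load in $\pi$
is at least $\frac34$.
\end{lem}
{\bf Proof}\quad
Take $r$ from Lemma \ref{shares}(ii), and let $P=\{a\in\pi:r(a)>0\}$.
It suffices to show that $\Phi=\sum_{a\in P}e(a,\pi)\ge\frac34$.

Let $L$ be the number of lines of $\pi$ that meet $P$,
and let $B$ be the $|P|\times L$ incidence matrix of $P$ with these lines.
Then $BB^{T}=J+{\rm diag}(d_\pi(a)-1)$, where $J$ is the all-ones matrix.
This matrix is positive definite, so $L\ge|P|$.

Let $V$ be obtained from $B$ by replacing each entry $1$, in position $(a,\ell)$ say,
by $\sqrt{r(a)/r(\ell)}$. The diagonal entries of $V^TV$ equal $1$.
For $\ell\ne\ell'$, its $(\ell,\ell')$ entry is $\sqrt{p(a,\ell)p(a,\ell')}$
if the two lines meet in a point $a\in P$, and is $0$ otherwise.
So the eigenvalues $\mu_1\ge\cdots\ge\mu_{|P|}$ of $VV^T$ satisfy
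$\sum\mu_i=L$ and $\sum\mu_i^2=L+2\Phi$. Therefore
\begin{equation}\label{trace}
2\Phi=\sum_{i=1}^{|P|}(\mu_i-1)^2+L-|P|.
\end{equation}
Applying $V^T$ to the unit vector $(\sqrt{r(a)})_{a\in P}$, we get
$$
\mu_1\ \ge\ \sum_{\ell\subseteq\pi}r(\ell)=\sum_{a\in P}r(a)d_\pi(a)\ \ge\ 2.
$$
If $L>|P|$, then (\ref{trace}) gives $2\Phi\ge2$.
If $d_\pi(a)\ge3$ for all $a\in P$, then $\mu_1\ge3$ and $2\Phi\ge4$.

So assume that $L=|P|$ and that $d_\pi(c)=2$ for some $c\in P$.
Then $\pi$ is the union of two lines $\ell_1,\ell_2$ through $c$,
and every other line of $\pi$ consists of one point from each of them.
Put $s_i=|\ell_i|-1$ and $j_i=|\ell_i\cap P|-1$.
We have $|P|=1+j_1+j_2$ and $L=2+j_1s_2+j_2s_1-j_1j_2$, whence
$$
0=L-|P|=(j_1-1)(j_2-1)+j_1(s_2-j_2)+j_2(s_1-j_1).
$$
If $j_1=0$, the right side equals $1+j_2(s_1-1)>0$. So $j_1\ge1$, and likewise $j_2\ge1$.
The three terms are then nonnegative and must all vanish.
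Thus $P=\pi$, and $\pi$ consists of a line $\{b_1,\ldots,b_s\}$ and one further point $b_0$.

Write $r_i=r(b_i)>0$, numbering the points so that $r_1\le\cdots\le r_s$.
Put $q_i=r_0/(r_0+r_i)$ for $1\le i\le s$.
Since $1-q_i$ is nondecreasing in $i$,
\begin{align*}
\Phi&=e_2(q_1,\ldots,q_s)+\frac{\sum_{i=1}^s r_i(1-q_i)}{\sum_{i=1}^sr_i}
\ \ge\ q_1q_2+\frac{r_1(1-q_1)+r_2(1-q_2)}{r_1+r_2}\\
&=1-\frac{2r_0r_1r_2}{(r_0+r_1)(r_0+r_2)(r_1+r_2)}\ \ge\ \frac34 ,
\end{align*}
where the last step uses $r_i+r_j\ge2\sqrt{r_ir_j}$.
\qquad$\Box$
\medskip

The beginning of this proof shows that any set $X$ of points in a plane
meets at least $|X|$ lines of the plane.
We need to know when this remains true after the lines through a given point are discarded.

\begin{lem}\label{structure}
Let $X$ be a subset of a plane $\pi$. For $b\in\pi\setminus X$, let $u(b)$ be the number
of lines of $\pi$ that meet $X$ and do not contain $b$.
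Suppose that a point $a$ lies on a line of $\pi$ disjoint from $X$, and that $u(a)<|X|$.
Then one of the following holds.

{\em(i)}\quad $\pi\setminus\{a\}$ is a line.

{\em(ii)}\quad There is an integer $s\ge2$ such that every line of $\pi$ has at most $s+1$ points,
$|\pi|\le s^2+s+1$, $|X|>s^2$, and $u(b)\ge s^2$ for all $b\in\pi\setminus X$.
\end{lem}
{\bf Proof}\quad
All lines in this proof are lines of $\pi$.
Since $u(a)<|X|$, there is a nonzero real function $f$ on $\pi$, vanishing outside $X$,
such that $f(\ell)=0$ for every line $\ell$ not containing $a$.
Take a point $a'\ne a$ on a line through $a$ that is disjoint from $X$.
Then $f(a')=0$, and $f(\ell)=0$ for every line $\ell$ through $a'$. Hence $f(\pi)=0$.

Let $x\in\pi\setminus\{a\}$. Summing $f(\ell)$ over the lines through $x$ other than $ax$ gives
$(d_\pi(x)-1)f(x)+f(\pi)-f(ax)=0$, that is,
\begin{equation}\label{kernel}
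f(x)=\frac{f(ax)}{d_\pi(x)-1}.
\end{equation}
As $f\ne0$, some line $\ell$ through $a$ has $f(\ell)\ne0$.
As $f(\pi)=f(a)=0$, there are at least two such lines, say $\ell_1$ and $\ell_2$.
Put $T_i=\ell_i\setminus\{a\}$.
By (\ref{kernel}), $f$ vanishes nowhere on $T_i$, so $T_i\subseteq X$.
Summing (\ref{kernel}) over $T_i$ gives
$$
\sum_{x\in T_i}\frac1{d_\pi(x)-1}=1,\qquad i=1,2.
$$
Each $x\in T_1$ is joined to the points of $T_2$ by distinct lines other than $\ell_1$,
so $d_\pi(x)-1\ge|T_2|$. It follows that $|T_1|\ge|T_2|$.
By symmetry $T_1$ and $T_2$ have the same size $s$,
and then $d_\pi(x)=s+1$ for all $x\in T_1\cup T_2$.

If $s=1$, the point of $T_1$ lies only on the two-point line $\ell_1$ and on one other line.
That line is $\pi\setminus\{a\}$, and (i) holds.

Let $s\ge2$. Then $T_1\cup T_2$ is not collinear.
So every line misses some point $x$ with $d_\pi(x)=s+1$, and therefore has at most $s+1$ points.
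Counting along the lines through a point of $T_1$ gives $|\pi|\le1+(s+1)s$.
The $s^2$ lines joining $T_1$ to $T_2$ are distinct, meet $X$ and miss $a$.
Thus $s^2\le u(a)<|X|$.

Finally, let $b\in\pi\setminus X$ with $b\ne a$.
At most $s$ of these $s^2$ lines contain $b$, since $b\notin T_1$.
Each line through $a$ has at most $s$ points in $X$, and $|X|>s^2$,
so at least $s+1$ lines through $a$ meet $X$. At most one of them contains $b$.
Hence $u(b)\ge(s^2-s)+s=s^2$, and (ii) holds.
\qquad$\Box$
\medskip

For $t\ge0$ let $X_t=\{x\in E:w(x)\le t\}$.
Given a plane $\pi$ and a point $a\in\pi\setminus X_t$,
let $u_t(a,\pi)$ be the number of lines of $\pi$ that meet $X_t$ and do not contain $a$, and put
$$
m_t(a,\pi)=\max\Big\{\,p^*(a,\pi)\,|X_t\cap\pi|,\ \
k(a,\pi)\max_{\ell:\,a\in\ell\subseteq\pi}|X_t\cap\ell|\,\Big\}.
$$

\begin{lem}\label{key}
For every plane $\pi$ and every $t\ge0$,
$$
\sum_{a\in\pi\setminus X_t}m_t(a,\pi)\ \le\
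\sum_{a\in\pi\setminus X_t}\big(u_t(a,\pi)+e(a,\pi)\big).
$$
\end{lem}
{\bf Proof}\quad
We drop $t$ and $\pi$ from the notation, and put $X=X_t\cap\pi$ and $A=\pi\setminus X$.
We may assume that both sets are nonempty.
By Lemma \ref{shares}(i), a point of $A$ has share zero in every line that meets $X$.

We first show that, for every $a\in A$ and every line $\ell_0$ of $\pi$ through $a$,
\begin{equation}\label{second}
k(a)\,|X\cap\ell_0|\ \le\ u(a)+e(a).
\end{equation}
We may assume that $\ell_0$ meets $X$.
Let $\ell_1,\ldots,\ell_d$ be the lines of $\pi$ in which $a$ has a positive share.
They differ from $\ell_0$. Put $p_i=p(a,\ell_i)$ and choose $b_i\in\ell_i\setminus\{a\}$.
Let ${\cal H}$ be the set of lines $xb_i$ with $x\in X\cap\ell_0$ and $1\le i\le d$.
Each $h\in{\cal H}$ meets $\ell_0$ in a single point, which belongs to $X$.
Hence $|{\cal H}|\le u(a)$ and
$$
k(a)\,|X\cap\ell_0|=\sum_{h\in{\cal H}}\ \sum_{i:\,b_i\in h}p_i .
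$$
Every vector ${\bf z}$ with entries in $[0,1]$ satisfies $\sum z_i\le1+e_2({\bf z})$.
Indeed, both sides are affine in each entry,
and for a $0$--$1$ vector with $j$ ones the inequality reads $j\le1+\binom j2$.
Apply this to each inner sum.
Since two points $b_i,b_{i'}$ lie on at most one member of ${\cal H}$, we obtain (\ref{second}).

If $p^*(a)|X|\le u(a)$ for all $a\in A$, the lemma follows from (\ref{second}) term by term.
Otherwise some $a\in A$ has $p^*(a)>0$ and $u(a)<|X|$.
A line in which $a$ has a positive share is disjoint from $X$,
so Lemma \ref{structure} applies and leaves two cases.

{\bf Case 1.}\quad $\pi\setminus\{a\}$ is a line.
The lines of $\pi$ disjoint from $X$ are the two-point lines $ab$ with $b\in A\setminus\{a\}$.
Hence $\sum_{b\in A}k(b)=|A|-1$. Since $m(b)\le k(b)|X|$ for every $b\in A$,
$$
\sum_{b\in A}m(b)\ \le\ (|A|-1)|X|.
$$
On the other hand, the lines $ax$ with $x\in X$ show that $u(b)\ge|X|$
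for each $b\in A\setminus\{a\}$. This settles the case.

{\bf Case 2.}\quad Lemma \ref{structure}(ii) holds.
Put $j=|A|$ and $|X|=s^2+i$. Then $i\ge1$ and $i+j\le s+1$.
A point $b\in A$ has a positive share in at most $j-1<s$ lines of $\pi$,
and each line of $\pi$ through $b$ has at most $s$ points in $X$.
So the second term in the definition of $m(b)$ is at most $s^2p^*(b)$,
and hence $m(b)=p^*(b)|X|$.
By Lemma \ref{shares}(iii), some $c\in A$ has $p^*(c)\le\frac12$. Therefore
$$
\sum_{b\in A}m(b)\ \le\ \Big(j-\frac12\Big)(s^2+i)
= js^2-\frac{s^2}2+\Big(j-\frac12\Big)i .
$$
As $s\ge2$, we have $(j-\frac12)i\le\frac14(s+\frac12)^2\le\frac12s^2$.
Thus $\sum_{b\in A}m(b)\le js^2\le\sum_{b\in A}u(b)$.
\qquad$\Box$
\medskip

The last lemma explains the form of $m_t(a,\pi)$.

\begin{lem}\label{num}
Let ${\bf p}$ and ${\bf y}$ be nonnegative vectors with sums $k$ and $Y$
and largest entries $p^*$ and $y^*$. Then for every $N>0$,
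$$
kY\ \le\ Ne_2({\bf p})+\frac1N\,e_2({\bf y})+\max\{p^*Y,\ ky^*\}.
$$
\end{lem}
{\bf Proof}\quad
We may assume that $kY>0$. Put $\theta=\max\{p^*/k,\,y^*/Y\}\le1$.
Then $2e_2({\bf p})\ge k^2-p^*k\ge(1-\theta)k^2$, and similarly $2e_2({\bf y})\ge(1-\theta)Y^2$.
Hence
$$
Ne_2({\bf p})+\frac1N\,e_2({\bf y})\ \ge\ 2\sqrt{e_2({\bf p})e_2({\bf y})}\ \ge\ (1-\theta)kY,
$$
which is the assertion.
\qquad$\Box$
\\[7pt]
{\bf Proof of Theorem \ref{main}}\quad
For a point $a$, let ${\cal P}(a)$ be the set of planes through $a$
that contain a point of load less than $w(a)$. Put
$$
S(a)=\sum_{\pi\in{\cal P}(a)}e(a,\pi),\qquad S=\sum_{a\in E}S(a),\qquad Q=\sum_{a\in E}w(a)^2 .
$$

Two distinct lines through $a$ lie in exactly one plane, and at most $n-1$ lines pass through $a$.
By the Cauchy--Schwarz inequality,
\begin{equation}\label{pairs}
\sum_{\pi\ni a}e(a,\pi)=\frac12\Big(w(a)^2-\sum_{\ell\ni a}p(a,\ell)^2\Big)
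\ \le\ \frac{n-2}{2(n-1)}\,w(a)^2 .
\end{equation}
Sum this over $a$. By Lemma \ref{plane}, the pairs $(a,\pi)$ in which $a$ has least load in $\pi$
contribute at least $\frac34W_3$ to the left side. The other pairs contribute $S$. Thus
\begin{equation}\label{upper}
\frac34W_3+S\ \le\ \frac{n-2}{2(n-1)}\,Q .
\end{equation}
We claim that
\begin{equation}\label{lower}
S\ \ge\ \frac{nQ-W_2^2}{2(n-1)} .
\end{equation}

To prove the claim, put $g_a(x)=\max\{w(a)-w(x),0\}$,
and let $N(a)$ be the number of points $x$ with $g_a(x)>0$.
For a plane $\pi$ through $a$, put
$$
M(a,\pi)=\max\Big\{\,p^*(a,\pi)\,g_a(\pi),\ \
k(a,\pi)\max_{\ell:\,a\in\ell\subseteq\pi}g_a(\ell)\,\Big\}.
$$
Both $g_a(\pi)$ and $M(a,\pi)$ vanish unless $\pi\in{\cal P}(a)$.

Suppose that $N(a)>0$. For each $\pi\in{\cal P}(a)$, apply Lemma \ref{num} with $N=N(a)$
to the vectors ${\bf p}=(p(a,\ell))$ and ${\bf y}=(g_a(\ell))$,
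indexed by the lines of $\pi$ through $a$.
Since $g_a(a)=0$, the sum of ${\bf y}$ is $g_a(\pi)$.
We add the resulting inequalities.
By Lemma \ref{shares}(i), $p(a,\ell)g_a(\ell)=0$ for every line $\ell$ through $a$.
So only pairs of distinct lines contribute to the products $k(a,\pi)g_a(\pi)$,
and each such pair occurs in exactly one plane. Hence
$$
\sum_{\pi\in{\cal P}(a)}k(a,\pi)\,g_a(\pi)=w(a)\,g_a(E).
$$
In the same way, the terms $e_2({\bf y})$ add up to at most
$\frac12g_a(E)^2\le\frac12N(a)\sum_xg_a(x)^2$. We obtain
\begin{equation}\label{local}
w(a)\sum_xg_a(x)\ \le\ N(a)S(a)+\frac12\sum_xg_a(x)^2+\sum_{\pi\ni a}M(a,\pi).
\end{equation}
This also holds when $N(a)=0$, since then every term is zero.

Next we bound the last term of (\ref{local}), summed over $a$.
By Lemma \ref{shares}(i), a line that meets $X_t$ is divided entirely among points of $X_t$,
while any other line gives them nothing. So exactly $w(X_t)$ lines meet $X_t$.
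A line not containing $a$ lies in exactly one plane through $a$,
so $\sum_{\pi\ni a}u_t(a,\pi)\le w(X_t)$ for $a\notin X_t$.
Moreover, a plane through such a point $a$ belongs to ${\cal P}(a)$ if it meets $X_t$,
and has $m_t(a,\pi)=0$ if it does not.
Summing Lemma \ref{key} over the planes that meet $X_t$ therefore gives
\begin{equation}\label{level}
\sum_{a\notin X_t}\ \sum_{\pi\ni a}m_t(a,\pi)\ \le\ \sum_{a\notin X_t}\big(w(X_t)+S(a)\big).
\end{equation}
Now $a\notin X_t$ exactly when $t<w(a)$, and $g_a(x)$ is the length of the set
of those $t\in[0,w(a))$ for which $x\in X_t$. Consequently
$$
M(a,\pi)\le\int_0^{w(a)}m_t(a,\pi)\,dt,\qquad
\int_0^{w(a)}w(X_t)\,dt=\sum_xw(x)g_a(x).
$$
Integrating (\ref{level}) over $t\ge0$, we get
\begin{equation}\label{integrated}
\sum_a\sum_{\pi\ni a}M(a,\pi)\ \le\ \sum_{a,x}w(x)g_a(x)+\sum_aw(a)S(a).
\end{equation}

Sum (\ref{local}) over $a$ and insert (\ref{integrated}).
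Since $(w(a)-w(x))g_a(x)=g_a(x)^2$, the result is
$$
\frac12\sum_{a,x}g_a(x)^2\ \le\ \sum_a\big(N(a)+w(a)\big)S(a).
$$
A line in which $a$ has a positive share contains none of the $N(a)$ points of smaller load.
So there are at most $n-1-N(a)$ such lines, and $N(a)+w(a)\le n-1$. Also,
$$
\sum_{a,x}g_a(x)^2=\frac12\sum_{a,x}\big(w(a)-w(x)\big)^2=nQ-W_2^2 .
$$
This proves (\ref{lower}).

Combining (\ref{upper}) and (\ref{lower}) yields
\begin{equation}\label{strong}
W_2^2\ \ge\ \frac32(n-1)W_3+2Q .
\end{equation}
Since $Q\ge W_2^2/n$, we conclude that $\frac{n-2}{n}W_2^2\ge\frac32(n-1)W_3$,
which is (\ref{plp}).

Suppose that equality holds in (\ref{plp}).
Then $Q=W_2^2/n$, so all loads equal $W_2/n>0$, and (\ref{pairs}) is an equality for every $a$.
This forces every point to lie on $n-1$ lines.
Thus all lines have two points, $W_2=\binom n2$, and equality in (\ref{plp}) gives $W_3=\binom n3$.
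Since every three points now lie in exactly one plane, every plane has exactly three points.
Conversely, if every plane has exactly three points, then every line has two.
So $W_2=\binom n2$ and $W_3=\binom n3$, and equality holds.
\qquad$\Box$

\begin{rem}
{\em
The term $S$ in (\ref{upper}) cannot be discarded, because $Q$ may be much larger than $W_2^2/n$.
Take a projective plane of order $q$ and replace one of its lines by the
$\binom{q+1}2$ pairs of its points. This gives a geometric lattice of rank three
with $W_2^2/n\sim\frac94q^2$ as $q\to\infty$.
However the lines are divided, these $q+1$ points receive a total load of at least $\binom{q+1}2$,
so that $Q\ge q^2(q+1)/4$.
}
\end{rem}

\section{Applications of Theorem \ref{main}}

Our first application is that Mason's conjecture holds at every index,
in its strongest form, up to rank four.

\begin{coro}\label{rankfour}
A finite geometric lattice of rank $\rho\le4$ with $n$ points satisfies
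$$
W_i^2\ \ge\ \frac{i+1}{i}\cdot\frac{n-i+1}{n-i}\,W_{i-1}W_{i+1},\qquad 0<i<\rho .
$$
In particular, its Whitney numbers of the second kind are log-concave.
\end{coro}
{\bf Proof}\quad
The case $i=1$ is $W_2\le\binom n2$, and the case $i=2$ is Theorem \ref{main}.
Let $i=3$, so that $\rho=4$ and $W_4=1$.
If $n=4$, the lattice is Boolean and equality holds.
If $n\ge5$, then $\frac43\cdot\frac{n-2}{n-3}\le2$.
Every line is the intersection of two planes, so $W_2\le\binom{W_3}2$ and $W_3^2>2W_2$.
\qquad$\Box$
\medskip

For configurations of points, the theorem can be stated in terms of densities.

\begin{coro}\label{points}
Suppose that $n\ge3$ points of an affine or projective space over any field
span exactly $\alpha\binom n2$ lines. Then they span at most $\alpha^2\binom n3$ planes.
\end{coro}
{\bf Proof}\quad
Collinear points span no plane. Otherwise the subspaces spanned by the points form a
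geometric lattice of rank at least three, and we put $W_2=\alpha\binom n2$ in (\ref{plp}).
\qquad$\Box$
\medskip

Points in general position in ${\mathbb R}^3$ give equality.
Corollary \ref{points} therefore shows that the best constant in Purdy's
inequality \cite{Purdy} is $c=\frac32$, and that the same constant works over every field.

We close the section with two examples relating Theorem \ref{main} to the PF property.

\begin{ex}
{\em
The Whitney numbers of the Dowling lattice of a group of order $m$ are PF
(see \cite[Example 5]{WY}), so they satisfy (\ref{newton}).
That proof uses a recurrence for the whole lattice and gives no information about
the geometric lattice generated by a subset of its points.
Such a lattice may have lines with $m+2$ points,
so Seymour's theorem covers all of them only for $m\le2$.
Theorem \ref{main} applies to all of them for every $m$.
}
\end{ex}

\begin{ex}
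{\em
Four points in general position in a plane have Whitney numbers $1,4,6,1$.
The polynomial $1+4x+6x^2+x^3$ has discriminant $-139$, and hence two non-real zeros.
So Whitney numbers need not be PF even in rank three,
although they always satisfy (\ref{plp}).
}
\end{ex}

\section{Concluding Remarks}

The construction in Lemma \ref{shares} makes sense in every rank,
since the flats of rank $i$ can be divided among the flats of rank $i-1$ that they contain.
The proof of (\ref{lower}), on the other hand, is special to $i=2$.
It compares the loads of any two points by means of the line joining them,
whereas two flats of rank $i-1\ge2$ need not lie in a common flat of rank $i$.
The examples of \cite{DLLW,DLW,Larson} show that no argument can work for all $i$.
We do not know whether $W_3^2\ge W_2W_4$ holds in every finite geometric lattice.

\end{document}
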